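# Chaotic viscous shocks and a Riemann problem with no vanishing viscosity limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theory of time-periodic viscous shocks raises two questions: which motions can occur inside a shock layer, and whether they can affect the inviscid limit. Both are studied here for symmetric, strictly hyperbolic, genuinely nonlinear systems with identity viscosity. It is shown that every smooth vector field governs the layer of some Lax shock, up to a $C^1$-small error and a rescaling of time, and that its attractors correspond to nonlinearly stable shocks. This yields stable time-periodic and chaotic Lax shocks, and a Lax shock that is a vanishing viscosity limit but has no steady profile. A chaotic layer is then used to construct a Riemann problem whose viscous solutions are uniformly bounded and strongly precompact but have uncountably many limit points. Convergence is also shown to fail for smooth data, and for an open set of bounded data.

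**Contents.** 1. Introduction. 2. Outline of the method. 3. Construction of the flux. 4. Coordinates near the layer. 5. Dynamics and stability of the layer. 6. The inviscid limit. 7. Summary and open problems.

## 1 Introduction

We study shock layers of the system
$$u_t+f(u)_x=\varepsilon u_{xx},\qquad x\in\mathbb R,\quad u\in\mathbb R^N,\tag{1.1}$$
that is, solutions that tend to constant states $u_\pm$ as $x\to\pm\infty$ in a frame moving with the shock. The classical layers are steady. Texier and Zumbrun [TZ] and Sandstede and Scheel [SS] showed how time-periodic layers can bifurcate from steady ones. Beck, Sandstede and Zumbrun [BSZ] proved that spectrally stable time-periodic Lax shocks are nonlinearly stable, and asked for examples.

Two larger questions lie behind that request. How complicated can the motion inside a layer be? Can it still be felt as $\varepsilon\to0$? The second question concerns the proposal, going back to Gelfand [Ge], to define the correct solution of $u_t+f(u)_x=0$ as the limit of solutions of (1.1). We show that the motion is essentially arbitrary, and that it can prevent this limit from existing even for a Riemann problem.

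All our systems satisfy the classical structural assumptions.

**Hypothesis (H).** The state space is a bounded open box $\Omega\subset\mathbb R^N$, and $f=\nabla\Phi$ with $\Phi\in C^\infty$. On $\overline\Omega$, the eigenvalues of $f_u$ are simple and every characteristic field is genuinely nonlinear.

In particular, $|u|^2/2$ is an entropy compatible with the viscosity. We cut $\Phi$ off outside a neighborhood of $\overline\Omega$, so that bounded data generate unique global solutions. The solutions below stay in $\Omega$ and do not see this cutoff.

A *standing Lax shock* is a pair $(u_-,u_+)$ with $f(u_-)=f(u_+)$, nonzero characteristic speeds, and exactly $N-1$ *outgoing* speeds (negative at $u_-$ or positive at $u_+$). It satisfies the *Liu–Majda condition* if the outgoing eigenvectors and $u_+-u_-$ span $\mathbb R^N$.

**Theorem 1.** *Let $X$ be a smooth vector field on $\mathbb R^d$, let $B=\{|m|\le M\}$, and let $\eta_0>0$. Set $N=2d+1$ and $\varepsilon=1$. There exist*

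- *a flux satisfying (H), with a standing Lax shock $(u_-,u_+)$ satisfying the Liu–Majda condition,*
- *a $C^1$ vector field $Y$ with $\|Y-X\|_{C^1(B)}<\eta_0$, and constants $c_0,c,k>0$,*
- *a continuous function $U(x;m)$ on $\mathbb R\times B$ such that $m\mapsto U(0;m)$ is injective,*

*with the following properties for each compact $Y$-invariant set $K$ in the interior of $B$.*

*(i) If $m(t)\in K$ solves $\dot m=c_0Y(m)$, then $U(x;m(t))$ solves (1.1) for $t\in\mathbb R$ and has values in $\Omega$. Uniformly in $m\in K$, we have $U(x;m)=u_\pm+O(|x|^{-1/2})$ as $x\to\pm\infty$.*

*(ii) Suppose that $K$ is asymptotically stable, and let $m_0\in K$ and $\eta_1>0$. If $\|\cosh(kx)v_0\|_{H^1}$ is sufficiently small, the solution $u$ with data $U(\cdot;m_0)+v_0$ stays in $\Omega$. There are a shift $x_*$ and a solution of $\dot m=c_0Y(m)$ with $|x_*|+|m(0)-m_0|\le\eta_1$ and*
$$|u(x+x_*,t)-U(x;m(t))|\le\eta_1e^{k|x|-ct},\qquad t\ge0.$$
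*Moreover, the $L^\infty$-distance from $u(\cdot+x_*,t)$ to $\{U(\cdot;m):m\in K\}$ tends to zero.*

**Corollary 1.1.** *Each of the following occurs for a flux satisfying (H).*

*(a) For $N=5$, there is a nonstationary time-periodic Lax shock whose small perturbations, in the sense of (ii), converge uniformly to space-time translates of it.*

*(b) For $N=7$, there is an attracting family of Lax shock layers on which the flow is a hyperbolic strange attractor.*

*(c) For $N=7$, there is a Lax shock that has a stable time-periodic profile and is the vanishing viscosity limit of its own Riemann data, but has no steady profile in $\Omega$.*

Our main result concerns the inviscid limit. From now on $u^\varepsilon$ denotes the solution of (1.1) with data independent of $\varepsilon$.

**Theorem 2.** *For $N=9$, there are a flux satisfying (H) and a standing Lax shock $(u_-,u_+)$ with the following properties. The solutions $u^\varepsilon$ with data $u_\pm$ for $\pm x>0$ stay in $\Omega$. Every sequence $\varepsilon_n\to0$ has a subsequence along which they converge in $L^1_{\rm loc}$ to an entropy solution. There are a coordinate $u_i$ and a constant $c>0$ such that, for every $\sigma\in\{-1,1\}^{\mathbb Z}$, one of these limits satisfies*
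$$\sigma_k\big[\mathcal M(2\cdot4^k)-\mathcal M(4^k)\big]\ge c\,4^k\quad\text{for all }k\in\mathbb Z,\qquad \mathcal M(t):=\int_{-6t}^0u_i(x,t)\,dx.\tag{1.2}$$
*In particular, $u^\varepsilon$ does not converge, even in distributions. It has uncountably many limit points that are not self-similar.*

The last assertion holds because $\mathcal M$ is linear for a self-similar solution. Since $u^\varepsilon(x,t)=u^1(x/\varepsilon,t/\varepsilon)$, the theorem also shows that the large-time behavior of $u^1$ is not described by any self-similar wave pattern.

The proof of Theorem 2 adjusts one parameter of the flux. The next result needs no such adjustment. Its mechanism is the temporal phase of a time-periodic layer.

**Theorem 3.** *In each of the following cases there is a flux satisfying (H) for which $u^\varepsilon$ stays in $\Omega$ for small $\varepsilon$, but does not converge in distributions on $\mathbb R\times(0,10)$:*

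*(a) $N=8$, for certain $C^\infty$ data with compactly supported derivative;*

*(b) $N=7$, for all data in a nonempty open subset of $L^\infty(\mathbb R,\mathbb R^7)$.*

We now relate these results to earlier work. Convergence of $u^\varepsilon$ is known for scalar laws [Kr], for strictly hyperbolic systems with data of small total variation [BB], and near strong shocks that have stable steady profiles [Ro]. For many $2\times2$ systems, uniform bounds give convergence along subsequences [Di]. Theorems 2 and 3 show that the theorem of Bianchini and Bressan [BB] does not extend to large data, even if (H), uniform bounds and compactness are granted.

Riemann problems with several admissible solutions were found in [AMPZ], but multiplicity does not by itself prevent viscosity from choosing one. Failure of selection is known for passive scalars in rough velocity fields [CCS]. We know of no earlier example for (1.1) under (H) with Riemann data or smooth data. Corollary 1.1(c) contrasts with the admissibility theory of weak shocks (see [Br]) and with the convex scalar case, where magnifying $u^\varepsilon$ at a shock produces a steady profile [BCS].

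The closest work on unsteady layers is by Barker, Freistühler and Zumbrun [BFZ]. They observed numerically a Hopf bifurcation from an already unstable shock, in a $3\times3$ system with convex entropy. From their example, which they attribute to a suggestion of Bianchini, we take the idea of a Burgers shock carrying a symmetric system with rotating eigenvectors.

We also use several other known ideas:

- the realization of vector fields on invariant manifolds, due to Poláčik [Po] (see [CW] for a use in travelling waves);
- exponential weights [Sa] and integrated variables [Go];
- a standard argument for topological horseshoes [KY];
- orbits without time averages, called historic by Ruelle [Ru].

Our fluxes are designed for the purpose and are not physical models. The shocks in Theorems 2 and 3(a) are of Lax type but violate the Liu–Majda condition. The shock in Theorem 3(b) is undercompressive. Stability in Theorem 1 is proved directly, without the spectral conditions of [BSZ].

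We describe the mechanism in §2, construct the flux in §3, and introduce coordinates in §4. Theorem 1 is proved in §5 and the remaining results in §6.

## 2 Outline of the method

This section is informal and is not used in the proofs.

The first component $r$ of $u$ is very close to the Burgers shock $\bar r(x)=-\tanh(x/2)$. Since $\bar r$ is monotone, a flux that depends on $r$ acts on the other components like a flux that depends on $x$. These components come in pairs $(p,q)$. The speed of $p$ points toward the shock on both sides, so $p$ collects in a bump $m\rho(x)$ of mass $m$. The speed of $q$ points away from the shock.

A coupling of size $b$ between $p$ and $q$ keeps their speeds from crossing. It also tilts the outgoing direction to about $(-b/2,1)$ on the left and $(b/2,1)$ on the right. A term of size $\gamma$ in the flux of $q$ reads the masses $m$ from the heights of the bumps. It sends $q$-mass to the left at the rate $\gamma X(m)$, and the opposite amount to the right. Because of the tilt, these waves also carry $p$-mass, and conservation forces
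$$\dot m\approx b\gamma X(m).$$

Outside the layer the system splits into scalar Burgers equations, so outgoing waves generate no incoming ones. Exponential weights then give a spectral gap that is compatible with the nonlinearity.

Finally, an outgoing component $q_0$ without tilt can be emitted indefinitely, at a rate $\gamma X_0(m(t))$. On the inviscid scale one sees time averages of $X_0$ along the orbit $m(t)$, and these need not converge.

## 3 Construction of the flux

### 3.1 Definition

The unknown is $u=(r,s,\sqrt\mu\,w)$. The scalar $s$ is needed only for Theorem 3 and is otherwise deleted. The vector $w$ consists of $d$ pairs $w_j=(p_j,q_j)$, $1\le j\le d$, together with one of the following:

- nothing more (**type O**);
- one more pair $w_0=(p_0,q_0)$ (**type L**);
- one more scalar $q_0$ (**type U**).

The inputs are a radius $M$ and smooth functions $X_j(m,s)$ of $(m,s)\in\mathbb R^d\times\mathbb R$, one for each $q_j$. We write $X=(X_1,\dots,X_d)$ and set
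$$\gamma=\delta^4,\qquad b=\delta^5,\qquad\kappa=\delta^6,\qquad k_j=j+3,\qquad\Lambda=d+5.$$
We choose first $\delta>0$ and then $\mu>0$ sufficiently small. Unless stated otherwise, constants $C,c$ and $O$-terms in the proofs are independent of $\delta$ and $\mu$, and are uniform over compact families of inputs. Constants $C_\delta$ may depend on $\delta$.

Fix smooth odd functions $a,a_0$ with
$$a=r,\ a_0=0\ \text{ on }[0,\tfrac18],\qquad r\le a\le1,\ 0\le a_0\le a\ \text{ on }[0,\tfrac12],\qquad a=a_0=1\ \text{ on }[\tfrac12,\infty).$$
Let $\beta_j\equiv1$ for $j\ge1$. Let $\beta_0\in C_c^\infty(-\frac12,\frac12)$ have values in $[0,1]$ and equal $1$ on $[-\frac14,\frac14]$. With $\bar r(x)=-\tanh(x/2)$, choose $\chi\in C_c^\infty(\frac14,\frac12)$ such that $\int\chi(\bar r(x))\,dx=1$. Note that $|\bar r|>\frac34$ for $|x|\ge2$.

Put $\alpha_j(x)=k_ja(\bar r(x))$, except that $\alpha_0=3a_0(\bar r)$ in type U. Define $\rho_j$ and $\varrho_j$ by
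$$\rho_j'=\alpha_j\rho_j,\qquad\int\rho_j\,dx=1,\qquad\varrho_j(\bar r(x))=\rho_j(x).$$
Thus $\rho_j$ is a multiple of $e^{-k_j|x|}$ for $|x|\ge2$.

For each pair, let $e_j^\pm(r)$ be smooth orthonormal eigenvectors of
$$A_j(r)=k_j\begin{pmatrix}a(r)&b\beta_j(r)\\ b\beta_j(r)&-a(r)\end{pmatrix},\qquad\text{and set}\qquad \Psi_j=\tfrac12w_j\cdot A_jw_j+\tfrac\kappa6\sum_\pm(e_j^\pm\cdot w_j)^3 .$$
In type U, set
$$\Psi_0=-\tfrac32a_0(r)q_0^2-\tfrac\kappa6a(r)q_0^3+b\,r\beta_0(r)q_0 .$$
Finally, let
$$H=\chi(r)\sum_j\frac{q_j}{\varrho_j(r)}X_j\Big(\frac{p_1}{\varrho_1(r)},\dots,\frac{p_d}{\varrho_d(r)},s\Big),\qquad\Psi=\sum_j\Psi_j-\gamma H,$$
and $\Phi=r^3/6+\Lambda s^2/2+\kappa s^3/6+\mu\Psi$. For $\varepsilon=1$, system (1.1) becomes
$$\begin{aligned}r_t+(r^2/2+\mu\Psi_r)_x&=r_{xx},\\ s_t+(\Lambda s+\kappa s^2/2+\mu\Psi_s)_x&=s_{xx},\\ w_t+(\nabla_w\Psi)_x&=w_{xx}.\end{aligned}\tag{3.1}$$
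The state space is
$$\Omega=\{|r|<2,\ |s|<12,\ |p_j|<P,\ |q_j|<\delta^3\},\qquad P=1+M\max_j\|\rho_j\|_\infty .$$

On each of the regions $\mp r\ge\frac12$, the flux $\nabla_w\Psi$ equals a function $F_\pm(w)$ of $w$ alone, and (3.1) decouples completely. The components $y$ of $w$ along the eigenvectors solve
$$y_t+(\lambda y+\kappa'y^2/2)_x=y_{xx},\qquad|\lambda|=k_j+O(b^2),\quad|\kappa'|=\kappa.\tag{3.2}$$

To describe these eigenvectors, let $\theta=\frac12\arctan b$. Let $R(x)$ be the block-diagonal matrix that rotates each pair $j\ge1$ by the angle $\theta a(\bar r(x))$ and is the identity on the block $j=0$. For $\pm x\ge2$, the columns of $R(x)$ are eigenvectors of $F_\pm'$. The $p$-columns are incoming and the $q$-columns are outgoing. In a pair $j\ge1$, the outgoing directions are
$$(-\sin\theta,\cos\theta)\ \text{ on the left},\qquad(\sin\theta,\cos\theta)\ \text{ on the right}.\tag{3.3}$$

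It follows that, in types O and L without $s$, the states $u_-=(1,0)$ and $u_+=(-1,0)$ form a standing Lax shock. By (3.3), it satisfies the Liu–Majda condition in type O.

### 3.2 Hyperbolicity and genuine nonlinearity

**Proposition 3.1.** *The flux satisfies (H).*

**Proof.** We use the variables $(r,s,w)$, in which the flux is smooth up to $\mu=0$. Simplicity and genuine nonlinearity of an eigenvalue are open conditions on compact sets. It therefore suffices to check them at $\mu=0$, where the Jacobian is block triangular with diagonal blocks $r$, $\Lambda+\kappa s$ and $D_w^2\Psi$.

*Types O and L.* Put $\ell=(a^2+b^2)^{1/2}$. The eigenvalues of $A_j$ are $\pm k_j\ell$ for $j\ge1$, and $\pm3\ell(1+O(b^2))$ for $j=0$. Also $|r|\le2\ell$ on $\overline\Omega$. Hence these eigenvalues, $r$ and $\Lambda+\kappa s$ are separated by at least $\ell/2\ge b/2$, and by at least $\frac18$ on $\operatorname{supp}\chi$. The matrix $D_w^2\Psi$ differs from $\operatorname{diag}(A_j)$ by $O(\kappa)$ off $\operatorname{supp}\chi$ and by $O(\gamma)$ on it. So all eigenvalues are simple, and each unit eigenvector $e$ of $D^2_w\Psi$ can be chosen within $O(\delta)$ of some $e_j^\pm$.

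The derivative of the corresponding eigenvalue along $e$ is
$$D_w^3\Psi[e,e,e]=\kappa(1+O(\delta))-\gamma D_w^3H[e,e,e].$$
On $\operatorname{supp}\chi$, the vector $e$ is within $O(\gamma)$ of a coordinate direction. Since $H$ is linear in $q$, its pure third derivatives are $O(|q|)$. The last term is thus $O(\gamma\delta^3)=O(\delta\kappa)$, and the field is genuinely nonlinear. For the eigenvalues $r$ and $\Lambda+\kappa s$, the corresponding derivatives are $1$ and $\kappa$.

*Type U.* The same argument applies to the $s$-field and to the pairs. For $|r|\ge\frac18$ it also applies to the fields of $r$ and $q_0$. The latter has speed $-3a_0+O(\gamma)$ and coefficient $-\kappa a(1+O(\delta))$.

It remains to treat these two fields for $|r|\le\frac18$ and $\mu=\nu^2>0$. In the rest of this proof, $O$-terms may depend on $\delta$. Here $s$ decouples and $\Psi_0=brq_0-\kappa rq_0^3/6$. The two eigenvalues $\lambda$ are bounded away from those of the pairs. In an eigenvector, the pair components are therefore bounded multiples of the $r$-component.

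Let $b_1=b-\kappa q_0^2/2$. If the $r$-component vanished, the first row of the eigenvalue equation would force the $q_0$-component to vanish too, because $\mu b_1\ne0$. So each eigenspace is one-dimensional, and $\lambda$ is simple by symmetry of $f_u$.

Normalize the $r$- and $q_0$-components to be $1$ and $\tau/\nu$. Then
$$\lambda=r+\nu b_1\tau+O(\mu),\qquad(\lambda+\kappa rq_0)\tau=\nu b_1 .$$
Hence $r=\nu b_2(\tau^{-1}-\tau)+O(\mu)$, where $b_2=b_1/(1+\kappa q_0)\in[b/2,2b]$. The third derivative of $\Phi$ along the eigenvector is
$$1+O(\mu)-3\kappa q_0\tau^2-\frac{\kappa r}{\nu}\tau^3=1+\kappa b_2\tau^4-\kappa(b_2+3q_0)\tau^2+O(\nu)(1+\tau^4).$$
This is positive for small $\nu$, because $1+\kappa b_2\tau^4\ge2\sqrt{\kappa b_2}\,\tau^2$ and $\kappa|b_2+3q_0|\le4\delta^9\ll\sqrt{\kappa b_2}$. ∎

## 4 Coordinates near the layer

### 4.1 The weighted linear problem

Let $D(r)$ be the diagonal matrix with entries $k_ja(r)$ for $p_j$ and $-k_ja(r)$ for $q_j$, with $a_0$ in place of $a$ for $q_0$ in type U. Set
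$$L=\partial_x^2-D(\bar r)\partial_x,\qquad\omega_i(x)=\exp\Big(-\int_0^xD_{ii}(\bar r)\Big).$$
The weight $\omega_i$ is proportional to $1/\rho_j$ for $p_j$ and to $\rho_j$ for $q_j$. Define
$$\mathcal H=\{V:\omega_i^{1/2}V_i\in L^2\},\qquad\mathcal X=\{V:\omega_i^{1/2}V_i\in H^{7/4}\},\qquad\langle V\rangle_j=\int\rho_jV_{q_j}\,dx .$$
Let $\mathcal H_0$ and $\mathcal X_0$ be the subspaces on which all $\langle V\rangle_j$ vanish. We write $\|\cdot\|$ for the norm of $\mathcal X$. By Sobolev embedding,
$$\omega_i^{1/2}(|V_i|+|\partial_xV_i|)\le C\|V\|.\tag{4.1}$$

**Lemma 4.1.** *There is $c>0$ such that $\|e^{tL}V\|\le Ct^{-7/8}e^{-2ct}\|V\|_{\mathcal H}$ for $V\in\mathcal H_0$. The same holds if we append a component with $D_{ii}(r)=r$ and $\omega_i=\cosh^2(x/2)$.*

**Proof.** Write $\alpha=D_{ii}(\bar r)$. Conjugation by $\omega_i^{1/2}$ turns $\partial_x^2-\alpha\partial_x$ into $\partial_x^2-\alpha^2/4+\alpha'/2$. So $L$ is self-adjoint on $\mathcal H$, its essential spectrum lies in $(-\infty,-\frac14]$, and $\mathcal X$ is the domain of $(1-L)^{7/8}$. Its quadratic form is $-\sum\int\omega_i|\partial_xV_i|^2$. The kernel thus consists of the constants in the $q$-components, and its orthogonal complement is $\mathcal H_0$. On $\mathcal H_0$ the spectrum is negative and bounded away from zero. The spectral theorem gives the estimate. ∎

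### 4.2 The nonlinear equations

Assume that $\mp r\ge\frac12$ for $\pm x\ge2$. Write $w=W_x$, where
$$W_t=W_{xx}-\nabla_w\Psi(r,s,W_x).\tag{4.2}$$
For $j\ge1$, let $\Xi_j$ equal $(bZ_j,1)$ in the $j$th pair and zero elsewhere, with
$$Z_j(x)=\int_{-\infty}^x\rho_j+\tfrac12\big(a(\bar r(x))-1\big).$$
Let $\Xi_0$ be the constant unit vector in the $q_0$-direction. Since $Z_j=\rho_j/\alpha_j$ for $|x|\ge2$, each $\Xi_j$ lies in $\mathcal X$. If $\tilde V:=R^{-1}W$ lies in $\mathcal X$, we can decompose it uniquely as
$$\tilde V=\sum_jz_j\Xi_j+V,\qquad z_j=\langle\tilde V\rangle_j,\quad V\in\mathcal X_0.\tag{4.3}$$
Put $m=b(z_1,\dots,z_d)$. Let $w^0$ have components $p_j=m_j\rho_j$ for $j\ge1$ and all other components zero. With $n:=R^{-1}(w_x-\nabla_w\Psi)-LV$, equation (4.2) becomes
$$\dot z_j=\langle n\rangle_j,\qquad V_t=LV+n-\sum_j\langle n\rangle_j\Xi_j.\tag{4.4}$$

**Lemma 4.2.** *For $|x|\le2$,*
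$$w=w^0+V_x+bK_1,\qquad n=\gamma\nabla_wH(r,s,w)+(D(\bar r)-D(r))w+bK_2+bK_3(x,r,s,w).\tag{4.5}$$
*Here $K_1,K_2$ are linear in $(m,V,V_x)$ with $O(1)$ coefficients, and $K_3$, $\partial_wK_3$, $b\,\partial_rK_3$ are $O(1)$ on bounded sets. On each half-line $\pm x>2$,*
$$y:=R^{-1}w=\tilde V_x=w^0+V_x,\qquad n_i=g_i(y_i),\qquad\tilde V_t=L\tilde V+n,\tag{4.6}$$
*where $g_i$ is a quadratic polynomial with $g_i(0)=0$ and $O(b)$ coefficients.*

**Proof.** We have $R=I+O(b)$ together with its derivatives, and $\theta=b/2+O(b^3)$. Hence, in the $j$th pair and in $C^1[-2,2]$,
$$(R\Xi_j)_x=\big(bZ_j'-\theta\,(a(\bar r))_x,\,0\big)+O(b^2)=b(\rho_j,0)+O(b^2).$$
Also $(R\Xi_0)_x=0$. This gives the formula for $w$. Since $w^0_x=D(\bar r)w^0$, it also gives $R^{-1}w_x=LV+D(\bar r)w+bK_2$.

By the definition of $\Psi$, we have $R^{-1}\nabla_w\Psi=D(r)w-\gamma\nabla_wH-bK_3$. The bound on $\partial_rK_3$ follows from $|\partial_re_j^\pm|\le C/b$.

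For $|x|>2$, the matrix $R$ is constant, $Z_j'=\rho_j$ and $L\Xi_j=0$. So (4.6) follows from (3.2). ∎

The function $H$ was chosen so that
$$\langle\nabla_wH(\bar r,s,w^0)\rangle_j=\int\chi(\bar r(x))X_j(m,s(x))\,dx,\tag{4.7}$$
which equals $X_j(m)$ when $s$ is absent.

### 4.3 Outgoing waves

The norm of $\mathcal X$ allows outgoing components to grow in $x$. We control them with the next lemma and its mirror image on $x<-2$.

**Lemma 4.3.** *Let $t_0\ge-\infty$, and consider the region $x>2$, $t>t_0$.*

*(a) Suppose $\varphi_t+\alpha(x,t)\varphi_x=\varphi_{xx}$, where $|\alpha-k_j|\le\frac12$ and $|\varphi|\le C'e^{k_jx/2}$ for some $C'$. Then $|\varphi|$ is bounded by its supremum on $\{x=2\}\cup\{t=t_0\}$. The second set is omitted if $t_0=-\infty$.*

*(b) Every bounded solution of $\varphi_t+\lambda\varphi_x+\kappa'\varphi_x^2/2=\varphi_{xx}$, with $\kappa'\neq0$, satisfies $|\varphi_x|\le C'\min(x,t-t_0)^{-1/2}$ for $x\ge3$, $t\ge t_0+1$ and some $C'$.*

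**Proof.** For finite $t_0$, part (a) is the maximum principle for solutions of exponential growth. For $t_0=-\infty$, compare on $t\ge t_1$ with the supersolution $\sup|\varphi(2,\cdot)|+C'e^{k_jx/2-(t-t_1)}$, and let $t_1\to-\infty$.

In (b), $e^{-\kappa'\varphi/2}$ is a bounded solution of the heat equation in the frame of speed $\lambda$. Apply the interior gradient estimate on a parabolic cylinder of duration comparable to $\min(x,t-t_0)$. ∎

## 5 Dynamics and stability of the layer

We use type O without $s$. Write $r=\bar r+bG_x$, so that
$$G_t=G_{xx}-\bar rG_x+n_G,\qquad n_G=-\tfrac b2G_x^2-\tfrac\mu b\Psi_r .$$
We append $G$ to $V$ and $\tilde V$ as in Lemma 4.1, and append $n_G$ to $n$.

For $|x|\le2$, the term $n$ is now a function of $(x,m,V,V_x)$. By Lemma 4.2, for small $\mu$,
$$n=\gamma\nabla_wH(\bar r,w^0+V_x)+O(b)\quad\text{in }C^1\text{ on bounded sets of }(m,V,V_x),\tag{5.1}$$
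where the leading term has no $G$-component. For $|x|>2$, the term $n_G$ has the form in (4.6).

We truncate $n$ as follows. For $|x|\le2$, we multiply it by a fixed cutoff in $(m,V(x),V_x(x))$ that equals $1$ when $|m|\le M+1$ and $|V|+|V_x|\le1$. For $|x|>2$, we multiply $g_i(y_i)$ by a fixed cutoff that equals $1$ when $|y_i|\le P+1$.

For $v=(m,V)\in\mathbb R^d\times\mathcal X_0$, system (4.4) becomes
$$\dot m=\mathcal F_1(v),\qquad V_t=LV+\mathcal F_2(v).\tag{5.2}$$
The map $\mathcal F=(\mathcal F_1,\mathcal F_2)$ takes values in $\mathbb R^d\times\mathcal H_0$, has global Lipschitz constant $C\gamma$, and satisfies $\mathcal F(0)=O(\gamma)$. Here we use that $n$ is diagonal for $|x|>2$, where the weights of different components are not comparable.

### 5.1 The invariant manifold

We follow the Lyapunov–Perron method [He, Ze]. We include the proof because $\mathcal F$ need not be Fréchet differentiable.

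**Proposition 5.1.** *System (5.2) has an invariant graph $V=h(m)$. The maps $h$ and $m\mapsto\mathcal F(m,h(m))$ are $C^1$, and $\|h(0)\|+\|Dh\|\le C\gamma$. For each solution $v(t)$, $t\ge0$, and each point $v^0$ of the graph, there is a solution $v^*(t)$ on the graph with*
$$\|v(t)-v^*(t)\|\le Ce^{-ct}\|v(0)-v^0\|.\tag{5.3}$$

**Proof.** For $t\le0$, consider
$$m(t)=m_0-\int_t^0\mathcal F_1(v)\,d\tau,\qquad V(t)=\int_{-\infty}^te^{(t-\tau)L}\mathcal F_2(v)\,d\tau.\tag{5.4}$$
By Lemma 4.1, the right side is a contraction with constant $C\gamma$ in the norm $\sup e^{ct}\|v(t)\|$. Put $h(m_0)=V(0)$. Then $\|h(0)\|$ and the Lipschitz constant of $h$ are $O(\gamma)$. The graph consists exactly of the points with a backward orbit of growth $O(e^{-ct})$, so it is invariant.

By dominated convergence, $\mathcal F$ has directional derivatives $\mathcal F'(v)v'$. They are linear in $v'$, bounded by $C\gamma\|v'\|$, and continuous in $v$ for fixed $v'$. Let $v'(t)$ solve the linearization of (5.4) in a given direction of $m_0$.

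The difference quotients of $v(t)$ in this direction are bounded by $Ce^{-ct}$. Along any sequence of increments tending to zero, let $\Delta(t)$ be the upper limit of their distance to $v'(t)$. Subtracting the integral equations, and using the Lipschitz bound and Fatou's lemma, we obtain
$$\sup e^{ct}\Delta\le C\gamma\sup e^{ct}\Delta .$$
Hence $\Delta=0$. The same argument, applied to $v'$ at a convergent sequence of base points, shows that $v'(0)$ is continuous in $m_0$. This proves the $C^1$ statements.

Let $v^0(t)$ be the orbit through $v^0$. Take a smooth function $\psi(t)$ that is $0$ for $t\le0$ and $1$ for $t\ge1$. Then $v^0+\psi(v-v^0)$ solves (5.2) on $\mathbb R$ up to an error of size $C\|v(0)-v^0\|$ supported in $[0,1]$. We correct this error by the same contraction, now on $\mathbb R$, integrating the $m$-equation from $+\infty$. The correction is bounded by $Ce^{-ct}\|v(0)-v^0\|$ for all $t\in\mathbb R$. The corrected solution therefore lies on the graph and satisfies (5.3). ∎

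### 5.2 Proof of Theorem 1

Let $c_0=b\gamma$ and $k=k_d$. Set $Y_j(m)=\gamma^{-1}\langle n(m,h(m))\rangle_j$, so that the flow on the graph is $\dot m=c_0Y(m)$. By (5.1), (4.7) and Proposition 5.1,
$$\|Y-X\|_{C^1(B)}\le C(\gamma+b/\gamma)\le C\delta .$$
Let $U(\cdot;m)$ be the function $(r,\sqrt\mu\,w)$ determined by $(m,h(m))$. By (4.5), $p_j(0)=\rho_j(0)m_j+O(\gamma)$ in $C^1(B)$. Hence $U(0;\cdot)$ is injective.

*Part (i).* Along an orbit in $K$ we have $\|V\|\le C\gamma$. By (4.1) and Lemma 4.2:

- $r=\bar r+O(b\gamma)$ everywhere;
- $w=w^0+O(\gamma)$ for $|x|\le2$;
- the incoming components of $y$ equal $m_j\rho_j+O(\gamma)$ for $|x|>2$.

Each outgoing component of $y$ satisfies the assumptions of Lemma 4.3(a), with $t_0=-\infty$ and drift $D_{ii}-g_i'(y_i)$. It is therefore $O(\gamma)$. Thus all cutoffs are inactive, $|p_j|\le P-1+C\gamma$, and $|q_j|\le C\gamma\ll\delta^3$. We have obtained a solution of (3.1) in $\Omega$.

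Lemma 4.3(a), with drift $D_{ii}-g_i(y_i)/y_i$, also shows that the outgoing components of $\tilde V$ are bounded by $C_\delta$. Lemma 4.3(b) then gives the decay $O(|x|^{-1/2})$ for their derivatives. The other components of $U-u_\pm$ decay exponentially by (4.1).

*Part (ii).* Let $x_*$ be half the integral of the $r$-component of $v_0$. After translation by $x_*$, the initial value of $r-\bar r$ has integral zero, so it has an exponentially decaying antiderivative $bG$. By (3.3), we can choose an antiderivative of the $w$-component of $v_0$ whose limits at $\pm\infty$ are both outgoing.

Translation is strongly continuous on $\mathcal X$, and $R$ is constant for $|x|\geq2$. The translated data therefore define a point $v(0)\in\mathbb R^d\times\mathcal X_0$, which tends to $(m_0,h(m_0))$ as $\|\cosh(kx)v_0\|_{H^1}\to0$.

Solve (5.2) with these data and apply (5.3). Since $K$ is asymptotically stable, the orbit $m(t)$ underlying $v^*$ stays in $B$ and tends to $K$. In particular, $\|V(t)\|\le C\gamma$. The argument of part (i), now with $t_0=0$, shows that the cutoffs are inactive and that the solution stays in $\Omega$. The weighted estimate follows from (5.3) and (4.1).

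Lemma 4.3 also gives $|u-u_\pm|\le C_\delta\min(|x|,t)^{-1/2}$ for large $\pm x$ and $t$. Combining this with the weighted estimate on bounded intervals and with the uniform decay in (i), we obtain convergence in $L^\infty$. ∎

## 6 The inviscid limit

For data $u_0$, we have $u^\varepsilon(x,t)=u(x/\varepsilon,t/\varepsilon)$, where $u$ solves (3.1) with data $u_0(\varepsilon x)$. These data are not close to a layer, so we first need to follow the solution while the layer forms.

### 6.1 Tracking the layer

Let $r^\circ,s^\circ$ solve the first two equations of (3.1) with $\mu=0$. We use the following condition, in which $t_0\ge0$, $0\le\eta\le b^3$, and $C_0$ is an absolute constant.

**(C)** There is a path $\xi(t)$ with $\xi(t_0)=0$ and $|\dot\xi|\le\eta$ such that, for $t\ge t_0$,
$$|r^\circ(x+\xi,t)-\bar r(x)|\le b+C_0e^{-(t-t_0)/5},\qquad\mp r^\circ(x+\xi,t)\ge\tfrac23\ \text{ for }\pm x\ge2 .$$

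**Lemma 6.1.** *Condition (C) holds in the following two cases.*

*(a) $t_0=0$ and $|r^\circ(x,0)+\operatorname{sgn}x|\le\eta'$, where $\eta'$ is a sufficiently small multiple of $\eta$. This includes $\eta=\eta'=0$.*

*(b) $t_0=3/\varepsilon$, $\eta=0$ and $r^\circ(x,0)=r_0(\varepsilon x)$ with $\varepsilon$ small, where $r_0$ is odd, nonincreasing and equal to $-1$ on $[1,\infty)$.*

**Proof.** We use the Hopf–Cole formula $r^\circ=-2\varphi_x/\varphi$, where $\varphi_t=\varphi_{xx}$.

(a) Put $J(x)=\exp(-\frac12\int_0^x(r^\circ(\cdot,0)+\operatorname{sgn}))$. Then $\varphi=\varphi_++\varphi_--\varphi_*$, where $\varphi_\pm$ and $\varphi_*$ solve the heat equation with data $Je^{\pm x/2}$ and $Je^{-|x|/2}$. Both $\varphi_*$ and $\partial_x\varphi_*$ are bounded by $1$.

The functions $-2\partial_x\log\varphi_\pm$ solve Burgers' equation with data within $\eta'$ of $\mp1$. Hence, for $t\ge1$,
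$$\partial_x\log\varphi_\pm=\pm\tfrac12+O(\eta'),\qquad\partial_t\log\varphi_\pm=\tfrac14+O(\eta'),\qquad\log\varphi_\pm(0,1)=\tfrac14+O(\eta').$$
Define $\xi(t)$ for $t\ge1$ as the point where $\varphi_+=\varphi_-$, and extend it linearly to $\xi(0)=0$. Then $\dot\xi=O(\eta')$, $\log(\varphi_+/\varphi_-)=(1+O(\eta'))(x-\xi)$, and $\varphi_++\varphi_-\ge ce^{t/5}$. Therefore
$$r^\circ=\bar r(x-\xi)+O(\eta'+e^{-t/5}).$$
This proves the first inequality in (C), and the second after a fixed time. For $\eta'=0$, oddness and comparison on each half-line give $\mp r^\circ\ge|\bar r|$ for $\pm x>0$. Continuous dependence then gives the second inequality on the remaining bounded time interval.

(b) Normalize $\varphi(x,0)$ to equal $e^{|x|/2}$ for $|x|\ge1/\varepsilon$. Then $\varphi-2e^{t/4}\cosh(x/2)$ and its $x$-derivative are bounded by $Ce^{1/(2\varepsilon)}$. So $|r^\circ-\bar r|\le Ce^{-1/(4\varepsilon)}$ for $t\ge3/\varepsilon$. ∎

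**Proposition 6.2.** *Assume (C). Let $u$ solve (3.1), and suppose that at time $t_0$ we have $(r,s)=(r^\circ,s^\circ)$, $|r|\le\frac32$ and $|s|\le\frac{23}2$. Suppose also that $w(t_0)=0$, or that the system is of type U and $|w(t_0)|\le\eta$.*

*Then there are functions $z_j(t)$ with $z_j(t_0)=0$ such that the following holds as long as $m=b(z_1,\dots,z_d)$ satisfies $|m|\le M$. The solution stays in $\Omega$, $|s-s^\circ|\le b$, and*
$$\dot z_j=\gamma\int\chi(\bar r(x))X_j\big(m,s(x+\xi,t)\big)\,dx+O\big(b+\gamma e^{-(t-t_0)/5}\big).\tag{6.1}$$
*In types L and U, moreover,*
$$\int_{-6t}^0q_0(x,t)\,dx=z_0(t)+O(1+\eta t).\tag{6.2}$$

**Proof.** We pass to the frame moving with $\xi$ and shift time so that $t_0=0$. We argue by continuity on an interval where $|m|\le M$ and
$$u\in\Omega,\qquad|r-r^\circ|+|s-s^\circ|\le b,\qquad\|V\|\le1,\tag{6.3}$$
with $V$ defined in Step 2. On this interval $\mp r\ge\frac12$ for $\pm x\ge2$. We improve each bound in (6.3).

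*Step 1: the components $r$ and $s$.* We have $r-r^\circ=G_x$, where $G(0)=0$ and
$$G_t+\alpha G_x-G_{xx}=-\mu\Psi_r,\qquad\alpha=\tfrac12(r+r^\circ)-\dot\xi .$$
The right side is supported in $[-2,2]$ and bounded by $C_\delta\mu$. Also $|\alpha|\le\Lambda+1$, and $\alpha\ge\frac12$ for $x\le-2$. Define a bounded function $\varphi\ge0$ by $\varphi(-\infty)=0$ and
$$\varphi'=\varphi'(-2)e^{(x+2)/2}\ \ (x\le-2),\qquad\varphi'=e^{(\Lambda+1)(2-x)}-1\ \ (|x|\le2),\qquad\varphi'=0\ \ (x\ge2).$$
Then $\alpha\varphi'-\varphi''\ge\mathbf 1_{[-2,2]}$, so $|G|\le C_\delta\mu$ by comparison. The parabolic gradient estimate gives $|r-r^\circ|\le C_\delta\mu$. The same argument applies to $s$, with $\alpha=\Lambda+\frac\kappa2(s+s^\circ)-\dot\xi$. For small $\mu$, this improves the second bound in (6.3).

*Step 2: the integrated variable.* Let $w^\pm$ solve the decoupled systems $w_t+(F_\pm(w)-\dot\xi w)_x=w_{xx}$ on $\mathbb R$, with data $w(0)$. By (3.2), $w^\pm=O(\eta)$. Take a smooth partition of unity $\pi_++\pi_-=1$ with $\pi_\pm=1$ for $\pm x\ge2$, and put $\hat w=\sum\pi_\pm w^\pm$. Define $E$ by
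$$E_x=-\sum_\pm\big[\pi_\pm'(F_\pm(w^\pm)-\dot\xi w^\pm)-2\pi_\pm'w_x^\pm-\pi_\pm''w^\pm\big].$$
Then $E$ is independent of $x$ on each half-line $\pm x\ge2$. An integration by parts shows that its oscillation is $O(\eta)$.

If $w(0)=0$, then $w^\pm=0$ and we take $E=0$. Otherwise the system is of type U. In each pair we then use (3.3) to choose the constant of integration so that $E$ is outgoing on both sides. In the $q_0$-component we take $E=0$ on the left. In all cases $|E|\le C\eta/b\le Cb^2$.

Now $w=\hat w+W_x$, where $W(0)=0$ and
$$W_t=W_{xx}+\dot\xi W_x-\nabla_w\Psi(r,s,\hat w+W_x)+\sum_\pm\pi_\pm F_\pm(w^\pm)+E .$$
Compare this with (4.2). For $|x|\le2$, the additional terms are $O(b)$. For $|x|>2$, they change $n_i$ by $O(b)\partial_x\tilde V_i$, plus a term $O(b)$ in the outgoing components only.

Thus $\tilde V=R^{-1}W$ solves a diagonal linear system with bounded coefficients and zero data. Its forcing is bounded on finite time intervals and has compactly supported incoming components. Hence $\tilde V$ is continuous in $t$ with values in $\mathcal X$. We define $z$ and $V$ by (4.3). They satisfy (4.4) with the modified $n$.

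*Step 3: the weighted estimate.* Let $e(t)=\sup_{|x|\le2}|r-\bar r|\le2b+C_0e^{-t/5}$. Lemma 4.2 gives
$$\|n-\gamma\nabla_wH(\bar r,s,w^0)\|_{\mathcal H}\le C\big[b+e(|m|+\|V\|)+\gamma(e+\|V\|)\big].\tag{6.4}$$
In particular $\|n\|_{\mathcal H}\le C$. So $|m|\le C\min(bt,1)$, and $e|m|\le Cb$. By Lemma 4.1,
$$\|V(t)\|\le C\int_0^t(t-\tau)^{-7/8}e^{-2c(t-\tau)}\big[\gamma+e^{-\tau/5}\|V(\tau)\|\big]\,d\tau .$$
We apply the singular Gronwall inequality on a fixed initial interval, after which the last term can be absorbed. This gives $\|V\|\le C\gamma$. Substituting into (6.4) and using (4.7), we obtain (6.1).

*Step 4: the pointwise bounds.* For $|x|\le2$ we have $w=w^0+O(\gamma)$. For $|x|>2$, the incoming components of $R^{-1}w$ equal those of $w^0$ up to $O(\gamma)$, by (4.1). The outgoing components solve scalar Burgers equations with initial and boundary values $O(\gamma)$. They are therefore $O(\gamma)$ by the maximum principle. So $u$ stays in a fixed compact subset of $\Omega$, which closes the continuity argument.

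*Step 5: the emitted mass.* Let $Q$ be the $q_0$-component of $W$. Then $Q=z_0+O(\gamma)$ on $[-2,2]$, and $|z_0|\le Ct$. For $x<-2$ we have $Q_t+\alpha Q_x=Q_{xx}$, with $|\alpha|\le4$ and zero data. Comparison gives $|Q|\le Ce^{x+5t}$ there. Hence $Q(0,t)-Q(x,t)=z_0(t)+O(1)$ for all $x\le-6t$. Adding $\hat w$ and returning to the original frame contributes $O(\eta t)$. This proves (6.2). ∎

In the slow time $\tau=b\gamma(t-t_0)$, equation (6.1) says that $m$ follows the vector field up to an error $O(\delta+e^{-(t-t_0)/5})$. The exponential term has total integral $O(b\gamma)$ in $\tau$.

We record two consequences, valid whenever $|m|\le M$ for all time.

*Compactness.* Consider Riemann data, so that $\xi=0$. For $|x|>2\varepsilon$, the characteristic components of $u^\varepsilon$ solve scalar viscous Burgers equations. By Tartar's theorem [Ta], uniformly bounded solutions of $y_t+g(y)_x=\varepsilon y_{xx}$ on an open set, with $g''\ne0$, are precompact in $L^1_{\rm loc}$ as $\varepsilon\to0$. Hence $u^\varepsilon$ is precompact. By dominated convergence, its limits are weak solutions with the given data and satisfy the entropy inequality.

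*An observable.* In types L and U, (6.2) gives
$$\mathcal M^\varepsilon(t):=\int_{-6t}^0q_0^\varepsilon(x,t)\,dx=\varepsilon z_0(t/\varepsilon)+O(\varepsilon+\eta t).\tag{6.5}$$
By (1.1), uniformly bounded solutions are equicontinuous in $t$ for the weak-$*$ topology. So if $u^{\varepsilon_n}$ converges in distributions, then $\mathcal M^{\varepsilon_n}(t)$ converges for every $t$ to the corresponding integral of the limit.

### 6.2 Proof of Corollary 1.1

We use two standard facts [KH]. A hyperbolic attractor of a flow persists under $C^1$-small perturbations, up to orbit equivalence. Orbits near a hyperbolic attracting cycle have an asymptotic phase.

For (a), apply Theorem 1 to a planar field with a hyperbolic attracting cycle. The asymptotic phase and the weighted estimate give local convergence to a single translate. The tail bounds in §5.2 make this convergence uniform. For (b), use the suspension of a Plykin attractor in a solid torus in $\mathbb R^3$.

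For (c), put $l^2=m_1^2+m_2^2$ and consider the field
$$\big((1-l^2)m_1-m_2,\ (1-l^2)m_2+m_1,\ 1-l^2(1+m_3)\big).$$
It has no zeros, and $\{l=1,\ m_3=0\}$ is a hyperbolic attracting cycle. Let $X$ be a translate whose cycle passes through $0$, and take $M=3$. Theorem 1 gives a stable time-periodic profile.

For the Riemann data, Lemma 6.1(a) and Proposition 6.2 apply with $\eta=0$. By (6.1), $m(t)$ stays near the cycle for all time. Thus $W$ is bounded on $[-2,2]$, and then on $\mathbb R$ by (4.6) and the maximum principle. The function $G$ of Step 1 is bounded too. So $u^\varepsilon$ differs from the rescaled function $(r^\circ,0)$ by the derivative of a function of size $C_\delta\varepsilon$. It converges to the shock in distributions, and hence strongly by compactness.

Suppose now that a steady profile exists in $\Omega$. It solves
$$r'=\tfrac12(r^2-1)+\mu\Psi_r,\qquad w'=\nabla_w\Psi .$$
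Translate it so that $r(0)=0$. For small $\mu$ we have $|r-\bar r|\le b$ on $[-2,2]$, and the equations decouple outside this interval. There each outgoing component solves $y'=\lambda y+\kappa'y^2/2$, so it grows away from the shock unless it vanishes. Hence $q_j(\pm2)=O(b)$.

On $[-2,2]$ we have $p_j'=\alpha_jp_j+O(\gamma)$. Therefore $p_j=m_j\rho_j+O(\gamma)$, with $m$ in a fixed compact set, and
$$(\rho_jq_j)'=-\gamma\chi(\bar r)X_j(m)+O(b).$$
Integration gives $X(m)=O(\delta)$. This is impossible for small $\delta$, because $X$ has no zeros. ∎

### 6.3 Proof of Theorem 2

We use type L without $s$, with $d=3$.

*The vector field.* Consider the Hénon map and the rectangles
$$T(\zeta)=(10-4\zeta_1^2-\zeta_2,\ \zeta_1/4),\qquad S_{\pm1}=\{1\le\pm\zeta_1\le2,\ |\zeta_2|\le1\}.$$
On $S_{\pm1}$ we have $|T_2|\le\frac12$. Moreover, $T_1\ge5$ on the sides $|\zeta_1|=1$, and $T_1\le-5$ on the sides $|\zeta_1|=2$.

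The map $T$ is an orientation-preserving diffeomorphism of $\mathbb R^2$, so it is smoothly isotopic to the identity. Hence there is a smooth compactly supported field $\mathbf v(\zeta,\vartheta)$ on $\mathbb R^2\times\mathbb R/\mathbb Z$, vanishing for $|\vartheta|\le\frac14$, whose flow from $\vartheta=0$ to $\vartheta=1$ equals $T$ on $[-3,3]^2$.

Embed in $\mathbb R^3$ a solid torus with coordinates $(\zeta,\vartheta)$, whose cross-section is a large disc. On it, define
$$X=(\mathbf v,1),\qquad X_0=h_1(\zeta_1)h_2(\vartheta),$$
and extend both smoothly to $\mathbb R^3$. Here $h_1=\pm1$ for $\pm\zeta_1\ge\frac12$, and $h_2$ is supported in $(0,\frac14)$ with integral $1$.

For $\lambda\in[-3,3]$, let $m_\lambda$ be the point $\zeta=(\lambda,0)$, $\vartheta=-\frac18$. Build the flux from the translates $X_j(\cdot+m_\lambda)$, with $M$ larger than the diameter of the torus. The same $\delta$ and $\mu$ work for all $\lambda$.

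For the Riemann data, Lemma 6.1(a) and Proposition 6.2 apply with $\eta=0$. The curve $m(t)+m_\lambda$ starts at $m_\lambda$. It is continuous in $(t,\lambda)$, because $W$ depends continuously on $\lambda$ in $L^\infty$ on bounded time intervals.

*Prescribing the itinerary.* Let $\tau_n$ be the slow time at which the lifted angle of this curve reaches $n\ge0$, and let $\zeta^n$ be the value of $\zeta$ at that time. By (6.1), $\tau_0=\frac18+O(\delta)$ and $\zeta^0=(\lambda,0)+O(\delta)$. Whenever $\zeta^n\in S_{\pm1}$, Gronwall's inequality shows that the curve stays in the torus for one more turn, and that
$$\zeta^{n+1}=T(\zeta^n)+O(\delta),\qquad\tau_{n+1}-\tau_n=1+O(\delta),\qquad b\,z_0\big|_{\tau_n}^{\tau_{n+1}}=\pm1+O(\delta).\tag{6.6}$$
Since $d\vartheta/d\tau=1+O(\delta)$ near these crossings, $\tau_n$ and $\zeta^n$ are continuous in $\lambda$.

Let $(i_n)_{n\ge0}$ be any sequence of signs. Suppose that, on a compact interval of parameters, $\zeta^n$ is defined, $|\zeta^n_2|\le1$, and the range of $\zeta_1^n$ contains $[-2,2]$. This holds for $n=0$. Choose a compact subinterval that $\zeta_1^n$ maps onto $i_n[1,2]$. On it $\zeta^n\in S_{i_n}$, and by (6.6) the same properties hold for $\zeta^{n+1}$.

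A parameter $\lambda$ in the intersection of these nested intervals satisfies $\zeta^n\in S_{i_n}$ for all $n$. For the corresponding flux, $|m|\le M$ for all time. So $u^\varepsilon$ stays in $\Omega$ and is precompact.

*The limit points.* Choose a sequence of signs $(o_l)_{l\ge0}$ in which every finite word occurs infinitely often. Set $i_0=1$ and
$$i_n=o_l\qquad\text{for }\tfrac34\cdot4^l\le n<3\cdot4^l ,$$
and fix the corresponding flux.

Take $\varepsilon=b\gamma4^{-l}$. The interval $4^k\le t\le2\cdot4^k$ for $u^\varepsilon$ corresponds to the slow times $4^{k+l}\le\tau\le2\cdot4^{k+l}$. Since $\tau_n=n(1+O(\delta))+O(1)$, all turns in this range have the sign $o_{k+l}$ once $l$ is large. By (6.5) and (6.6),
$$\mathcal M^\varepsilon(2\cdot4^k)-\mathcal M^\varepsilon(4^k)=\gamma4^k\big(o_{k+l}+O(\delta)\big)+O(4^{-l}).$$

Given $\sigma\in\{-1,1\}^{\mathbb Z}$, choose $l_n\to\infty$ with $o_{k+l_n}=\sigma_k$ for $|k|\le n$, and pass to a convergent subsequence. The limit satisfies (1.2) with $u_i=\sqrt\mu\,q_0$ and $c=\gamma\sqrt\mu/2$. ∎

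### 6.4 Proof of Theorem 3

We take $d=2$ and include $s$, so that $\Lambda=7$. We use type L for (a) and type U for (b).

*The vector field and the data.* Write $m=(-1,0)+l(\cos\vartheta,\sin\vartheta)$. Choose $\psi\in C_c^\infty(4,6)$ with $\int\psi=10$. Let $X$ be a smooth field that is given on $\frac12\le l\le\frac32$ by
$$l'=1-l,\qquad\vartheta'=\psi(s)-\sin2\vartheta .$$
Let $X_0=m_1$ and $M=3$. Note that $X_j(0,s)=0$ for all $j$ when $s\le4$.

Let $s_0$ be smooth and nonincreasing, with values in $[-1,11]$ and compactly supported derivative, and with $s_0(x)=-x/\Lambda$ on $[-10\Lambda,0]$.

- In case (a), take $\eta=0$ and $u_0=(r_0,s_0,0)$, where $r_0$ is smooth and as in Lemma 6.1(b).
- In case (b), take $\eta=b^3$. Let $u_0$ lie in an open $L^\infty$-ball about $(-\operatorname{sgn}x,s_0,0)$, whose radius is less than $\sqrt\mu\,\eta$ and less than the $\eta'$ of Lemma 6.1(a).

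The difference $s^\circ-s_0(\varepsilon(x-\Lambda t))$ solves a drift-diffusion equation with source $O(\kappa\varepsilon+\varepsilon^2)$. By the maximum principle,
$$s^\circ(x,t)=s_0(\varepsilon(x-\Lambda t))+O(\kappa+\varepsilon+\eta),\qquad t\le10/\varepsilon.\tag{6.7}$$

In case (b), Proposition 6.2 applies with $t_0=0$.

In case (a), oddness and comparison on $x\le0$ give $r^\circ(x,t)\ge\bar r(x+1/\varepsilon)$ there. So $\chi(r^\circ)\ne0$ implies $x\ge-1/\varepsilon-2$. At such points, (6.7) gives $s^\circ<4$ for $t\le3/\varepsilon$. Hence $(r^\circ,s^\circ,0)$ is the exact solution up to time $3/\varepsilon$, and Proposition 6.2 applies with $t_0=3/\varepsilon$.

In both cases the radial part of $X$ is independent of $s$. So (6.1) gives $l=1+O(\delta)$ for all $t\ge t_0$, and the solution stays in $\Omega$.

*The phase.* Let $\varepsilon\le b$. By (6.7), $s=\varepsilon t+O(b)$ in the layer for $t\le10/\varepsilon$. Thus the lifted angle, with $\vartheta(t_0)=0$, satisfies
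$$\dot\vartheta=b\gamma\big[\psi(\varepsilon t)-\sin2\vartheta+O(\delta+e^{-(t-t_0)/5})\big].\tag{6.8}$$
Consequently
$$\vartheta(7/\varepsilon)\ge\frac{b\gamma}{\varepsilon}(10-7-C\delta)-C\longrightarrow\infty\qquad\text{as }\varepsilon\to0.$$

The data $u_0(\varepsilon\,\cdot)$ are uniformly bounded and continuous in $\varepsilon$ in $L^1_{\rm loc}$. By parabolic continuous dependence, $\xi$, $W$ and $m$ are continuous in $\varepsilon$, locally uniformly in their arguments. Hence $\vartheta(7/\varepsilon)$ is continuous in $\varepsilon$. So there are $\varepsilon_n\to0$ with $\vartheta(7/\varepsilon_n)=n\pi$ for all large $n$.

On $[7/\varepsilon_n,10/\varepsilon_n]$ the term $\psi$ in (6.8) vanishes, and therefore $\vartheta=n\pi+O(\delta)$. On this interval $X_0=(-1)^n-1+O(\delta)$. By (6.1) and (6.5),
$$\mathcal M^{\varepsilon_n}(10)-\mathcal M^{\varepsilon_n}(7)=3\gamma\big((-1)^n-1+O(\delta)\big).$$
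The values for even and odd $n$ stay apart. So $u^\varepsilon$ does not converge in distributions. ∎

## 7 Summary and open problems

Strict hyperbolicity, genuine nonlinearity and a convex entropy exclude no structurally stable finite-dimensional dynamics from the layer of a Lax shock. In our examples that satisfy the Liu–Majda condition, the layer emits only a bounded amount of mass, and its motion disappears in the inviscid limit. Even then, the limiting shock need not have a steady profile. When the layer can emit mass indefinitely, the limit records time averages and phases of the motion, and it may fail to exist.

Three questions remain open.

1. The number of equations in Theorem 1 grows with the dimension of the vector field. We do not know whether a fixed $N$ suffices, or whether the layers of a physical system can be chaotic.
2. Theorem 3(b) is robust with respect to the data, but our proofs use exact decoupling outside the layer. We have not shown that convergence fails for an open set of fluxes.
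3. We do not know whether the dynamics of layers can prevent convergence when every shock present is a Lax shock satisfying the Liu–Majda condition.
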